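\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\met}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\dist}{dist}

\title{\bf The Hopf Problem for Weingarten Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an elliptic Weingarten relation $H=f(H^2-K)$ is satisfied by a compact immersed surface of $\R^3$ other than a round sphere if and only if it is satisfied by a circular cylinder. In that case it is satisfied by infinitely many non-congruent immersed tori. This extends Wente's theorem from constant mean curvature to every elliptic relation for which it can hold, with no assumption of integrability, uniform ellipticity or closeness to constant mean curvature. We also show that the corresponding statement is false for every genus greater than one.
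\end{abstract}

\section{Introduction}

An oriented surface immersed in $\R^3$ is a \emph{special Weingarten surface of elliptic type} when its mean curvature $H$ and its Gauss curvature $K$ are related by
\begin{equation}\label{wein}
H=f(H^2-K),\qquad\mbox{where}\quad 4s\,f'(s)^2<1\quad\mbox{for all } s.
\end{equation}
The inequality says that the relation is an elliptic equation for the surface. A constant $f$ gives the surfaces of constant mean curvature.

Hopf \cite{Ho} asked whether a compact immersed surface of constant mean curvature has to be a round sphere. The two classical partial answers hold for every relation \eqref{wein}. The surface is round if it has genus zero \cite{Ho,HW,Ch,Br}, and also if it is embedded \cite{Al}. Aledo, Espinar and G\'alvez \cite{AEG} showed that the first of these results is a consequence of the Codazzi equation alone. For constant mean curvature the general answer is negative, as Wente \cite{We} showed by constructing immersed tori. These tori were later described explicitly \cite{Ab,Wa}, all such tori were classified \cite{PS,Bo}, and Kapouleas \cite{Ka1,Ka2} obtained examples of every higher genus.

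Much of the theory of constant mean curvature has been carried over to \eqref{wein}. This includes rotational examples \cite{ST,FM}, height estimates and the structure of embedded ends \cite{RoS,AEG,BGLZ}, Bernstein theorems \cite{FGM} and, under additional conditions on $f$, the symmetry of embedded tori in $\mathbb S^3$ \cite{Bre}. Wente's theorem has remained outside this list. The constructions of tori quoted above rest on special properties of the sinh-Gordon equation, whereas for a general $f$ the Gauss equation is quasilinear and involves an arbitrary function. As far as we know, compact examples of positive genus in $\R^3$ were available only for constant mean curvature and for the linear relations obtained from it by taking parallel surfaces.

Our purpose is to answer Hopf's question for every elliptic relation. We obtain the following results.

\begin{enumerate}
\item A relation \eqref{wein} has a compact immersed solution other than a round sphere \emph{if and only if} a right circular cylinder is a solution. In that case it has infinitely many non-congruent immersed tori (Theorem \ref{main}).
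\item The existence of tori is a local property of the relation. Any smooth relation between the principal curvatures which holds for a circular cylinder, and is elliptic there, is satisfied by tori whose principal curvatures are as close as we wish to those of the cylinder (Theorem \ref{tori}).
\item Genus one cannot be replaced by any higher genus. There are elliptic relations whose compact solutions have exactly the genera $0$ and $1$ (Theorem \ref{genus}).
\end{enumerate}

The following picture motivates the construction, although the proofs do not use it. Suppose that we try to wrap a solution as a thin tube around a slightly bent curve. After one turn the tube fails to close, and its core has moved along the binormal by an amount proportional to the curvature. Over many turns the core therefore follows the vortex filament equation, and the Weingarten relation only affects the speed. Hasimoto \cite{Ha} observed that a planar elastica rotates rigidly under this equation. Euler's figure eight is a closed planar elastica, so the tube should close up when the figure eight has made a full revolution.

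The scheme of reflections by which we close the surface is Wente's. For constant mean curvature, the modulus of the figure eight already appears in the explicit formulas of Abresch \cite{Ab} and Walter \cite{Wa}. The new point is that the Codazzi equation forces the same elastica to appear for every relation.

The paper is arranged in four further sections. In Section \ref{s2} we solve the Codazzi equation near a cylinder and write the Gauss equation in a normal form. In Section \ref{s3} we construct doubly periodic solutions of that equation. This is a singular perturbation problem, with small divisors caused by the oscillations of Delaunay type. Section \ref{s4} solves the two period conditions and produces the tori. Finally, Section \ref{s5} contains the consequences for surfaces of elliptic type, together with an extension to $\mathbb S^3$ and $\mathbb H^3$.

\section{Weingarten pairs near a cylinder}\label{s2}

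All surfaces will be smooth, connected and oriented, and compact surfaces have no boundary unless we say otherwise. The principal curvatures are denoted by $k_1\geq k_2$. As in \cite{AEG}, a \emph{Codazzi pair} $(I,II)$ consists of a Riemannian metric and a quadratic form which satisfy the Codazzi equation of $\R^3$.

\begin{definition}
An elliptic germ is a smooth function $g$, defined near $0\in\R$, with $g(0)>0$ and $g'(0)<0$.
\end{definition}

We shall study the relation $k_1=g(k_2)$, which is satisfied by the cylinder of radius $1/g(0)$. After a homothety we may assume, and do so until the end of Section \ref{s4}, that
$$
g(0)=1,\qquad a:=-g'(0)>0 .
$$

It is classical that the Gauss and Codazzi equations of a Weingarten surface reduce to a single equation in suitable curvature line parameters (see \cite{Ei}). We need the following form of this reduction.

\begin{lemma}\label{normal}
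There exist smooth functions $k_1,k_2,A,B,\alpha,\rho$ of a variable $t$, defined on an interval around $0$, with $k_1=g(k_2)>k_2$ and $A,B,\alpha'>0$, which have the following property. For every smooth function $t(u,v)$ with values in that interval,
\begin{equation}\label{pair}
I=A^2du^2+B^2dv^2,\qquad II=k_1A^2du^2+k_2B^2dv^2
\end{equation}
is a Codazzi pair, and it satisfies the Gauss equation of $\R^3$ if and only if
\begin{equation}\label{gauss}
a\,t_{vv}+\alpha(t)_{uu}+\alpha(t)+a\,\rho(t)=0 .
\end{equation}
Moreover, if we put $p=k_1A$ and $q=k_2B$, then for some constant $\alpha_2$
\begin{equation}\label{taylor}
\begin{array}{ll}
A=1+at+O(t^2),\qquad & B=1+t+O(t^2),\\[1mm]
p=1+\frac a2\,t^2+O(t^3),\qquad & q=t+\alpha_2t^2+O(t^3),\\[1mm]
\alpha=t+\alpha_2t^2+O(t^3),\qquad & \rho=\frac23\,t^3+O(t^4).
\end{array}
\end{equation}
\end{lemma}

\begin{proof}
Put $k_1=g(s)$ and $k_2=s$, and define $A(s)$, $B(s)$ by
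$$
\frac{1}{A}\frac{dA}{ds}=\frac{-g'(s)}{g(s)-s},\qquad
\frac{1}{B}\frac{dB}{ds}=\frac{1}{g(s)-s},\qquad A(0)=B(0)=1 .
$$
These equations say that $dp=k_2\,dA$ and $dq=k_1\,dB$. The Codazzi equations of \eqref{pair} are $p_v=k_2A_v$ and $q_u=k_1B_u$, so they hold for every function $s(u,v)$.

Let $t$ and $\alpha$ be the functions of $s$ that vanish at $0$ and satisfy $dt=dA/(aB)$ and $d\alpha=dB/A$. Both have derivative $1$ at $s=0$. Taking $t$ as the independent variable, we obtain
\begin{equation}\label{system}
A'=aB,\qquad B'=\alpha'A,\qquad p'=aq,\qquad q'=\alpha'p .
\end{equation}
The Gauss equation $(A_v/B)_v+(B_u/A)_u+pq=0$ now becomes \eqref{gauss}, where $\rho$ is defined by $pq=\alpha+a\rho$.

Since $p(0)=1$ and $q(0)=0$, \eqref{system} gives the expansions of $A$, $B$ and $p$. It also gives $(q-\alpha)'=(p-1)\alpha'$, and so $q=\alpha+\frac a6t^3+O(t^4)$. Therefore
$$
pq=q+(p-1)q=\alpha+\frac a6\,t^3+\frac a2\,t^3+O(t^4),
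$$
which is the expansion of $\rho$.
\end{proof}

\begin{remark}
Up to third order in $t$, the higher derivatives of $g$ enter \eqref{gauss} only through the term $(\partial_u^2+1)\alpha(t)$, and the operator $\partial_u^2+1$ annihilates $\cos u$. This is why the limit problem of the next section does not depend on $g$. For $g(s)=1-s$, equation \eqref{gauss} is the sinh-Gordon equation $t_{uu}+t_{vv}+\sinh t\cosh t=0$.
\end{remark}

\section{Doubly periodic solutions}\label{s3}

We first recall Euler's elasticae. For $0<\kappa<1$, let $\sn,\cn,\dn$ be the Jacobi functions of modulus $\kappa$, and let ${\bf K}(\kappa)$, ${\bf E}(\kappa)$ be the complete elliptic integrals. We put
\begin{equation}\label{defphi}
\omega=\frac{2{\bf K}(\kappa)}{\pi},\qquad \Omega=(2\kappa^2-1)\,\omega^2,\qquad
\varphi_\kappa(y)=2\kappa\omega\cn(\omega y).
\end{equation}
The function $\varphi_\kappa$ is even and $2\pi$-periodic. Since $\cn''=(2\kappa^2-1)\cn-2\kappa^2\cn^3$, it solves
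\begin{equation}\label{elastica}
\varphi''-\Omega\,\varphi+\tfrac12\varphi^3=0 .
\end{equation}
The plane curve with curvature $\varphi_\kappa$ and arc length $y$ has tangent angle
$$
\theta_\kappa(y)=\int_0^y\varphi_\kappa=2\arcsin(\kappa\sn(\omega y)).
$$
Hence $\cos\theta_\kappa=1-2\kappa^2\sn^2(\omega y)$ and $\sin\theta_\kappa=-\varphi_\kappa'/\omega^2$, and
\begin{equation}\label{D0}
D_0(\kappa):=\int_0^\pi\cos\theta_\kappa\,dy=\pi\left(\frac{2{\bf E}(\kappa)}{{\bf K}(\kappa)}-1\right).
\end{equation}
We have $D_0'<0$, because ${\bf E}'<0<{\bf K}'$. In addition $D_0(1/\sqrt2)>0$, since the integrand is then non-negative, and $D_0\to-\pi$ as $\kappa\to1$. So $D_0$ has a unique zero $\kappa_*\in(1/\sqrt2,1)$. Let $\omega_*$ be the corresponding value of $\omega$. The closed curve
\begin{equation}\label{eight}
\Gamma(y)=\left(\int_0^y\cos\theta_{\kappa_*},\ -\frac{\varphi_{\kappa_*}(y)}{\omega_*^2}\right)
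\end{equation}
is \emph{Euler's figure eight}. The first coordinate axis passes through its node and separates its two lobes.

We fix a compact interval $J\subset(1/\sqrt2,1)$ with $\kappa_*$ in its interior. We write $\T=\R/2\pi\Z$, and we denote by $H^k_e$ the Sobolev space of functions on $\T$ or $\T^2$ that are even in each variable.

\begin{lemma}\label{nondeg}
For $\kappa\in J$, the operator $\frac{d^2}{dy^2}-\Omega+\frac32\varphi_\kappa^2$ is an isomorphism from $H^6_e(\T)$ onto $H^4_e(\T)$.
\end{lemma}

\begin{proof}
The operator is Fredholm of index zero, so it is enough to show that it is injective. Keep $\Omega>0$ fixed. For a modulus $\nu$ close to $\kappa$, the function
$$
2\nu\,\widetilde\omega\,\cn(\widetilde\omega y;\nu),\qquad \widetilde\omega=\sqrt{\Omega/(2\nu^2-1)},
$$
is an even solution of \eqref{elastica} with period $T(\nu)=4{\bf K}(\nu)\sqrt{(2\nu^2-1)/\Omega}$. Clearly $T(\kappa)=2\pi$ and $T'(\kappa)>0$. The derivative $\chi$ of this family at $\nu=\kappa$ is an even solution of the linearized equation, and
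$$
\chi(y+2\pi)-\chi(y)=-T'(\kappa)\,\varphi_\kappa'(y)\not\equiv0 .
$$
The even solutions of the linearized equation form a line, which is thus spanned by $\chi$. So none of them is $2\pi$-periodic, except zero.
\end{proof}

We look for solutions of \eqref{gauss} with small amplitude $\ep$ and long period $2\pi/\ep$ in $v$. This is the usual scaling for a modulated wave. The linearization of \eqref{gauss} at $t=0$ has the solution $\cos(v/\sqrt a)$, which corresponds to the rotational surfaces of Delaunay type, and we must avoid resonance with it.

\begin{definition}
Given $\ep>0$, put $\mu=1/(\ep\sqrt a)$. We say that $\ep$ is admissible if $\dist(\mu,\Z)\geq\mu^{-1/2}$.
\end{definition}

From now on, the constants in the symbols $O(\cdot)$ depend only on $g$ and $J$.

\begin{theorem}\label{periodic}
There exists $\ep_0>0$ such that, for every $\kappa\in J$ and every admissible $\ep<\ep_0$, equation \eqref{gauss} has a smooth solution on $\R^2$ of the form
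\begin{equation}\label{ansatz}
t=\ep\,\varphi(y)\cos x+\ep^2w(x,y),\qquad x=\lambda u,\quad y=\ep v,\quad \lambda=\sqrt{1+a\ep^2\Omega}.
\end{equation}
The functions $\varphi$ and $w$ are even and $2\pi$-periodic in each variable, and $\int_0^\pi w\cos x\,dx=0$ for all $y$. In the uniform norm, they depend continuously on $(\kappa,\ep)$ and satisfy
\begin{equation}\label{estimates}
\varphi=\varphi_\kappa+O(\ep^2),\qquad w=O(1),\qquad w(x+\pi,y)-w(x,y)=O(\ep).
\end{equation}
\end{theorem}

\begin{proof}
For $h\in H^4_e(\T^2)$ put
$$
P_1h=\frac1\pi\int_0^{2\pi}h\cos x\,dx,\qquad P_\perp h=h-(P_1h)\cos x .
$$
Let $Z\subset H^4_e(\T^2)$ be the kernel of $P_1$. We look for $(\varphi,w)$ in the space $X=H^6_e(\T)\times Z$, and we write $Y=H^4_e(\T)\times Z$.

\medskip
\noindent\emph{Step 1: splitting the equation.}
Write $\alpha=t+t^2\widehat\alpha(t)$ and $\rho=t^3\widehat\rho(t)$. After shrinking their interval of definition, we extend $\widehat\alpha$ and $\widehat\rho$ to smooth functions on $\R$. The extension is irrelevant, since our solutions will satisfy $t=O(\ep)$. With $z=\varphi\cos x+\ep w$, equation \eqref{gauss} reads
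\begin{equation}\label{scaled}
Lz+\ep\,(\lambda^2\partial_x^2+1)\big(z^2\widehat\alpha(\ep z)\big)+a\ep^2z^3\widehat\rho(\ep z)=0,
\end{equation}
where $L=a\ep^2\partial_y^2+\lambda^2\partial_x^2+1$. By Taylor's formula in $\ep$,
\begin{align*}
z^2\widehat\alpha(\ep z)&=\alpha_2\varphi^2\cos^2x+\ep Q_1+\ep^2R_1,
& Q_1&=2\alpha_2\varphi w\cos x+\widehat\alpha'(0)\varphi^3\cos^3x,\\
z^3\widehat\rho(\ep z)&=\tfrac23\varphi^3\cos^3x+\ep Q_2+\ep^2R_2,
& Q_2&=2\varphi^2w\cos^2x+\widehat\rho\,'(0)\varphi^4\cos^4x,
\end{align*}
where $R_1,R_2$ are smooth functions of the three real variables $\ep$, $\varphi\cos x$ and $w$. Recall that composition with a smooth function is a smooth map on the algebra $H^4(\T^2)$, with derivatives bounded on bounded sets. Thus $Q_i$ and $R_i$ define maps $X\to H^4_e(\T^2)$ which are bounded in $C^1$ on bounded sets, uniformly for $\ep\leq1$.

The operator $L$ multiplies the Fourier mode $\cos(mx)\cos(jy)$, $m,j\geq0$, by $1-\lambda^2m^2-j^2/\mu^2$. The space $Z$ is spanned by the modes with $m\neq1$. On $Z$ we consider the multipliers $L^{-1}$ and
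$$
M=L^{-1}(\lambda^2\partial_x^2+1)={\rm Id}-a\ep^2L^{-1}\partial_y^2 .
$$
For small $\ep$ we have $\lambda^2\geq1/2$, and then both of them have norm at most $1$ on the modes with $m\geq2$. On the modes with $m=0$, both multiply by $(1-j^2/\mu^2)^{-1}$. As $\ep$ is admissible,
$$
\left|1-\frac{j^2}{\mu^2}\right|=\frac{|\mu-j|\,(\mu+j)}{\mu^2}\geq\mu^{-3/2}.
$$
Consequently,
\begin{equation}\label{bounds}
\|L^{-1}\|,\ \|M\|\leq\left\{
\begin{array}{ll}
1&\mbox{on the modes with } m\geq2,\\[1mm]
\mu^{3/2}=O(\ep^{-3/2})&\mbox{on the whole of } Z.
\end{array}\right.
\end{equation}

On the modes with $m=1$, the operator $\lambda^2\partial_x^2+1$ is multiplication by $-a\ep^2\Omega$. Also, $P_1\cos^2x=0$ and $P_1\cos^3x=3/4$. We apply $(a\ep^2)^{-1}P_1$ and $\ep^{-1}L^{-1}P_\perp$ to \eqref{scaled}, and find that it is equivalent to the system
\begin{align}
\varphi''-\Omega\varphi+\tfrac12\varphi^3&=G_1,\label{E1}\\
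w+\alpha_2\varphi^2\cos^2x&=G_2,\label{E2}
\end{align}
where
\begin{align*}
G_1={}&-\ep P_1Q_2+\ep^2P_1\big(\Omega Q_1+\ep\Omega R_1-R_2\big),\\
G_2={}&-\ep\Big[MP_\perp Q_1+\tfrac{2a}3L^{-1}P_\perp(\varphi^3\cos^3x)\Big]\\
&+\ep^2\Big[a\alpha_2L^{-1}\big((\varphi^2)''\cos^2x\big)-MP_\perp R_1-aL^{-1}P_\perp(Q_2+\ep R_2)\Big].
\end{align*}

\medskip
\noindent\emph{Step 2: the right hand side is small.}
Since $P_1w=0$, the functions $Q_1$ and $\varphi^3\cos^3x$ have mean value zero in $x$. So the first bracket in $G_2$ involves only modes with $m\geq2$, and the small divisors do not affect it. The second bracket is $O(\ep^{-3/2})$ by \eqref{bounds}. Here we use that $(\varphi^2)''\in H^4$ when $\varphi\in H^6$. The same remarks apply to the derivatives with respect to $(\varphi,w)$. Hence the map $G=(G_1,G_2):X\to Y$ satisfies
\begin{equation}\label{small}
\|G\|+\|DG\|=O(\ep^{1/2})
\end{equation}
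on any fixed bounded subset of $X$.

The symbols of $L^{-1}$ and $M$ are continuous in $(\kappa,\ep)$ and locally uniformly bounded, as long as $\ep$ is admissible. So these operators are strongly continuous in $(\kappa,\ep)$, and $G$ is continuous in $(\kappa,\ep,\varphi,w)$.

\medskip
\noindent\emph{Step 3: existence.}
Let $F_\kappa:X\to Y$ be the map given by the left hand sides of \eqref{E1} and \eqref{E2}. It vanishes at $\xi_\kappa=(\varphi_\kappa,-\alpha_2\varphi_\kappa^2\cos^2x)$. Its differential $T_\kappa$ at that point is triangular, and it is an isomorphism by Lemma \ref{nondeg}. As $J$ is compact, the inverses $T_\kappa^{-1}$ are uniformly bounded, and there are $\delta,C>0$ independent of $\kappa$ such that
\begin{equation}\label{ball}
\|{\rm Id}-T_\kappa^{-1}DF_\kappa(\xi)\|\leq\tfrac14,\qquad
\|\varphi-\varphi_\kappa\|_{H^6}\leq C\,\|\varphi''-\Omega\varphi+\tfrac12\varphi^3\|_{H^4}
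\end{equation}
whenever $\xi=(\varphi,w)$ lies in the closed ball of radius $\delta$ around $\xi_\kappa$. By \eqref{small}, for small admissible $\ep$ we have $\|T_\kappa^{-1}G\|\leq\delta/4$ and $\|T_\kappa^{-1}DG\|\leq1/4$ on this ball. Thus
$$
\xi\longmapsto\xi-T_\kappa^{-1}\big(F_\kappa(\xi)-G(\xi)\big)
$$
maps the ball into itself with Lipschitz constant at most $1/2$. Its fixed point solves \eqref{E1} and \eqref{E2}, is bounded in $X$, and depends continuously on $(\kappa,\ep)$.

The function $t$ so obtained is $O(\ep)$, and it is of class $C^{2,1/2}$ by the Sobolev embedding. Equation \eqref{gauss} is elliptic because $a,\alpha'>0$. Hence $t$ is smooth by Schauder theory.

\medskip
\noindent\emph{Step 4: the estimates.}
Let $w_o=\frac12\big(w(x,y)-w(x+\pi,y)\big)$ be the part of $w$ formed by the modes with $m$ odd. All of them have $m\geq3$, and $\varphi^2\cos^2x$ contains no such mode. So \eqref{E2} and the first bound in \eqref{bounds} give $\|w_o\|_{H^4}=O(\ep)$. It follows that
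$$
P_1Q_2=2\varphi^2P_1(w_o\cos^2x)=O(\ep),
$$
and therefore $G_1=O(\ep^2)$ in $H^4$. The second inequality in \eqref{ball} now gives $\varphi=\varphi_\kappa+O(\ep^2)$.
\end{proof}

\section{The period problem}\label{s4}

Let $t$ be one of the solutions in Theorem \ref{periodic}. By Lemma \ref{normal} and the fundamental theorem of surfaces, there is an immersion $\psi:\R^2\to\R^3$, with unit normal $N$, whose fundamental forms are \eqref{pair}. It satisfies $k_1=g(k_2)$. We put
$$
e_1=\psi_u/A,\qquad e_2=\psi_v/B,\qquad e=e_2(0,0),\qquad U=\pi/\lambda,\qquad V=\pi/\ep,
$$
and we define the two \emph{periods}
$$
\Theta=\int_0^Up(t(u,0))\,du,\qquad D=\met{\psi(0,V)-\psi(0,0)}{e}.
$$
The next lemma is the reflection argument of \cite{We}.

\begin{lemma}\label{closing}
Suppose that $\Theta\notin\pi\Z$. Then, both for $u=0$ and for $u=U$,
\begin{equation}\label{Dformula}
D=\int_0^VB(t(u,v))\,\cos\left(\int_0^vq(t(u,v'))\,dv'\right)dv .
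\end{equation}
If $D=0$ and $\Theta=\pi+\pi/n$ for an integer $n\geq2$, then $\psi$ has periods $(2nU,0)$ and $(0,2V)$, and so it defines an immersed torus.
\end{lemma}

\begin{proof}
The function $t$ is invariant under the reflections of $\R^2$ in the four lines $u=0$, $u=U$, $v=0$ and $v=V$. Each of them preserves $I$ and $II$, and so it is induced by an isometry of $\R^3$ which also preserves the normal field $N$.

Take for instance the line $u=0$. At each of its points the isometry fixes $\psi$, $e_2$ and $N$, and it reverses $e_1$. So it is the reflection in a plane $\Pi_0$ that contains the curve $\psi(0,\cdot)$ and has normal $e_1$ along it. In the same way we obtain a plane $\Pi_1$ for $u=U$, and planes $\Lambda_0,\Lambda_1$ with normal $e_2$ for $v=0,V$. Looking at the four corners, we see that each $\Pi_i$ is orthogonal to each $\Lambda_j$.

As $t_v=0$ on $v=0$ and $t_u=0$ on $u=0,U$, the frame equations reduce to
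\begin{equation}\label{frame}
\begin{array}{llll}
\partial_ue_1=pN,\quad&\partial_uN=-p\,e_1,\quad&\partial_ue_2=0\quad&\mbox{on } v=0,\\[1mm]
\partial_ve_2=qN,&\partial_vN=-q\,e_2,&\partial_ve_1=0&\mbox{on } u=0,U.
\end{array}
\end{equation}
So $e_1(U,0)$ is obtained from $e_1(0,0)$ by a rotation of angle $\Theta$ in the plane $e^\perp$. Since $\Theta\notin\pi\Z$, the planes $\Pi_0$ and $\Pi_1$ meet along a line $\ell$ with direction $e$, and both $\Lambda_0$ and $\Lambda_1$ are orthogonal to $\ell$. Therefore $D$ is the signed distance from $\Lambda_0$ to $\Lambda_1$, and it equals $\met{\psi(u,V)-\psi(u,0)}{e}$ for every $u$. Now \eqref{Dformula} follows from the second line of \eqref{frame}, because $\psi_v=Be_2$ and $e_2(u,0)=e$.

Composing the reflections in pairs, we see that $\psi(u+2U,v)$ is obtained from $\psi(u,v)$ by a rotation of angle $2\Theta$ around $\ell$, and that $\psi(u,v+2V)=\psi(u,v)+2De$. This proves the last assertion.
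\end{proof}

The admissible values of $\ep$ form intervals whose length has order $\ep^2$. On such an interval $\Theta$ will only vary by an amount of order $\ep^3$. For this reason we need the orders of the errors in the next lemma.

\begin{lemma}\label{periods}
For $\kappa\in J$ and small admissible $\ep$ we have $\pi<\Theta<2\pi$. The periods are continuous functions of $(\kappa,\ep)$, and
\begin{equation}\label{asymp}
\Theta=\pi+\frac{\pi\omega^2}{2\mu^2}+O(\ep^4),\qquad \ep D=D_0(\kappa)+O(\ep^2).
\end{equation}
\end{lemma}

\begin{proof}
Since $\int_0^\pi w\cos x\,dx=\int_0^\pi\cos^3x\,dx=0$, along $y=0$ we have
$$
\int_0^\pi t^2\,dx=\frac\pi2\,\ep^2\varphi(0)^2+O(\ep^4),\qquad \int_0^\pi t^3\,dx=O(\ep^4).
$$
Moreover $\varphi(0)=2\kappa\omega+O(\ep^2)$. Using the expansion of $p$ in \eqref{taylor}, we get
$$
\Theta=\frac\pi\lambda\left(1+a\ep^2\kappa^2\omega^2\right)+O(\ep^4)
=\pi+\pi a\ep^2\left(\kappa^2\omega^2-\frac\Omega2\right)+O(\ep^4).
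$$
By \eqref{defphi}, the last parenthesis equals $\omega^2/2$. As $a\ep^2=\mu^{-2}$, this is the first formula. In particular $\pi<\Theta<2\pi$, so \eqref{Dformula} holds. The continuity of both periods then follows from Theorem \ref{periodic}.

Let $t_+(y)$ and $t_-(y)$ be the values of $t$ on $x=0$ and on $x=\pi$. Then \eqref{Dformula} says that, for either sign,
\begin{equation}\label{Dpm}
\ep D=\int_0^\pi B(t_\pm)\cos\theta_\pm\,dy,\qquad \theta_\pm(y)=\frac1\ep\int_0^yq(t_\pm).
\end{equation}
By \eqref{estimates}, $t_\pm=\pm\ep\varphi_\kappa+\ep^2w(0,y)+O(\ep^3)$. So \eqref{taylor} gives, for $0\leq y\leq2\pi$,
\begin{equation}\label{thetapm}
B(t_\pm)=1\pm\ep\varphi_\kappa+O(\ep^2),\qquad \theta_\pm=\pm\theta_\kappa+\ep\eta+O(\ep^2),
\end{equation}
where $\eta(y)=\int_0^y\big(w(0,\cdot)+\alpha_2\varphi_\kappa^2\big)=O(1)$ is the same for both signs. Hence
$$
B(t_\pm)\cos\theta_\pm=\cos\theta_\kappa\pm\ep\,(\varphi_\kappa\cos\theta_\kappa-\eta\sin\theta_\kappa)+O(\ep^2).
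$$
When we average the two formulas \eqref{Dpm}, the terms of order $\ep$ cancel. This gives the second formula in \eqref{asymp}.
\end{proof}

We can now construct the tori. They will be indexed by the set
$$
{\cal N}=\left\{n\geq2:\ \dist(\mu_n,\Z)\geq3\mu_n^{-1/2}\right\},\qquad \mu_n=\omega_*\sqrt{n/2},
$$
which does not depend on $g$. This set has density one in the positive integers. Indeed, there are $O(\sqrt j)$ integers $n\notin{\cal N}$ for which $j$ is the integer nearest to $\mu_n$. So only $O(n^{3/4})$ of the integers up to $n$ are excluded.

\begin{theorem}\label{tori}
Let $g$ be an elliptic germ. For every sufficiently large $n\in{\cal N}$ there is an immersed torus $\Sigma_n$ in $\R^3$ whose principal curvatures satisfy $k_1=g(k_2)$. Moreover:
\begin{enumerate}
\item $\Sigma_n$ is symmetric with respect to $n$ planes through a line $\ell$, at consecutive angles $\pi/n$, and with respect to a plane orthogonal to $\ell$.
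\item $|k_1-g(0)|+|k_2|=O(n^{-1/2})$ on $\Sigma_n$.
\item Up to rigid motions, the sets $n^{-1/2}\Sigma_n$ converge in the Hausdorff distance. The limit is homothetic to the set swept out by the figure eight \eqref{eight} when it rotates around the first coordinate axis. In particular, the diameter of $\Sigma_n$ tends to infinity.
\end{enumerate}
\end{theorem}

\begin{proof}
We use $(\kappa,\mu)$ as parameters, and consider the rectangle
$$
{\cal R}_n=\left\{(\kappa,\mu):\ |\kappa-\kappa_*|\leq\mu_n^{-7/4},\quad|\mu-\mu_n|\leq\mu_n^{-1/2}\right\}.
$$
If $n\in{\cal N}$ is large, then on ${\cal R}_n$ we have $\kappa\in J$ and $\dist(\mu,\Z)\geq2\mu_n^{-1/2}\geq\mu^{-1/2}$. Thus Theorem \ref{periodic} and Lemma \ref{periods} apply on the whole rectangle. The functions
$$
h_1=\ep D,\qquad h_2=\frac n\pi\,(\Theta-\pi)-1
$$
are continuous on it. Since $n=2\mu_n^2/\omega_*^2$, we obtain from \eqref{asymp}
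\begin{align*}
h_1&=D_0'(\kappa_*)\,(\kappa-\kappa_*)+O(\mu_n^{-2}),\\
h_2&=\frac{\omega^2\mu_n^2}{\omega_*^2\,\mu^2}-1+O(\mu_n^{-2})=-\frac{2(\mu-\mu_n)}{\mu_n}+O(\mu_n^{-7/4}).
\end{align*}
On the sides $\kappa=\kappa_*\pm\mu_n^{-7/4}$ the leading term of $h_1$ dominates the error, so $\pm h_1<0$ there. On the sides $\mu=\mu_n\pm\mu_n^{-1/2}$ the leading term of $h_2$ is $\mp2\mu_n^{-3/2}$, so $\pm h_2<0$ there. By the Poincar\'e--Miranda theorem, these sign conditions force $h_1$ and $h_2$ to have a common zero in ${\cal R}_n$. At that point $D=0$ and $\Theta=\pi+\pi/n$, and Lemma \ref{closing} provides the torus $\Sigma_n$.

The symmetries in the first assertion are generated by the reflections in $\Pi_0$, $\Pi_1$ and $\Lambda_0=\Lambda_1$. The second assertion holds because $t=O(\ep)$ and $\ep\sqrt n\to\sqrt{2/a}\,/\omega_*$.

For the third one we have to locate the axis. Take the origin of $\R^3$ at the point $\ell\cap\Lambda_0$, and put $N_0=N(0,0)$. Then $\psi(0,0)=-rN_0$ for some $r\in\R$. By \eqref{frame}, $e_1(u,0)=\cos\vartheta\,e_1(0,0)+\sin\vartheta\,N_0$, where $\vartheta=\int_0^up=x+O(\ep^2)$ for $0\leq u\leq U$. The plane $\Pi_1$ contains the origin, so $\met{\psi(U,0)}{e_1(U,0)}=0$. That is,
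\begin{align*}
r\sin\Theta=\int_0^UA\cos(\Theta-\vartheta)\,du
&=-\int_0^\pi\big(1+a\ep\varphi_\kappa(0)\cos x\big)\cos x\,dx+O(\ep^2)\\
&=-\frac\pi2\,a\ep\,\varphi_\kappa(0)+O(\ep^2).
\end{align*}
As $\sin\Theta=-\frac\pi2a\ep^2\omega^2+O(\ep^4)$, we find $\ep r=\varphi_\kappa(0)/\omega^2+O(\ep)$. On the other hand,
$$
\ep\,\psi(0,y/\ep)=-\ep rN_0+\int_0^yB(t_+)\,(\cos\theta_+\,e+\sin\theta_+\,N_0).
$$
By \eqref{thetapm} and the identity $\sin\theta_\kappa=-\varphi_\kappa'/\omega^2$, this curve converges uniformly to $\Gamma$, written in the basis $(e,N_0)$. Finally, the curves $\psi(2jU,\cdot)$ are the rotations of $\psi(0,\cdot)$ around $\ell$ by the angles $2\pi j/n$, and every point of $\Sigma_n$ is at distance $O(1)$ from one of them. This completes the proof.
\end{proof}

\begin{remark}
If $g$ is real analytic, then so are the tori, by the analyticity of the solutions of the elliptic equation \eqref{gauss}. For $g(s)=1-s$ the argument above is a proof of Wente's theorem, in which no explicit solution of the sinh-Gordon equation is used.
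\end{remark}

\section{Applications to surfaces of elliptic type}\label{s5}

We return to the global relations of the Introduction, in the generality of \cite{AEG}.

\begin{definition}
A smooth function $f$ on an interval $[0,s_0)$, $0<s_0\leq\infty$, is elliptic if $4sf'(s)^2<1$ for all $s$. We denote by ${\cal W}_f$ the family of oriented surfaces immersed in $\R^3$ which satisfy $H=f(H^2-K)$.
\end{definition}

We shall use the generalized Hopf theorem: a topological sphere in ${\cal W}_f$ is a round sphere. This is \cite[Theorem 1]{AEG} applied to $W(H,K)=H-f(H^2-K)$; see also \cite{HW,Ch,Br}.

\begin{theorem}\label{main}
For every elliptic function $f$, the following conditions are equivalent:
\begin{enumerate}
\item ${\cal W}_f$ contains a compact surface which is not a round sphere.
\item ${\cal W}_f$ contains a right circular cylinder, that is, $f(s)^2=s$ for some $s>0$.
\item ${\cal W}_f$ contains infinitely many immersed tori with pairwise non-congruent images.
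\end{enumerate}
\end{theorem}

\begin{proof}
In terms of $\tau=\sqrt{H^2-K}$, the relation says that the principal curvatures are
$$
k_1(\tau)=f(\tau^2)+\tau,\qquad k_2(\tau)=f(\tau^2)-\tau .
$$
Ellipticity means that $k_1'>0>k_2'$.

Let $\Sigma$ be as in the first condition. Being compact, it has a point with $K>0$. This excludes $f(0)=0$, since in that case $k_1\geq0\geq k_2$ everywhere. If $K$ were positive on the whole of $\Sigma$, then $\Sigma$ would be a topological sphere, and hence round. So $K$ vanishes at some point. There $H\neq0$, because $f(0)\neq0$, and $s=H^2$ satisfies $f(s)^2=s$. This is the second condition.

Assume now the second condition. Reversing the orientations, which changes $f$ into $-f$, we may suppose that $k_2(\tau_0)=0$ for some $\tau_0>0$. Then $g=k_1\circ k_2^{-1}$ is smooth near $0$, with $g(0)=2\tau_0>0$ and $g'(0)<0$. The tori given by Theorem \ref{tori} for this germ belong to ${\cal W}_f$. Their diameters tend to infinity, and so the third condition holds. It obviously implies the first one.
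\end{proof}

The second condition is automatic in the uniformly elliptic case, that is, when $f$ is defined on $[0,\infty)$ and $\sup4sf'(s)^2<1$, provided that $f(0)\neq0$. Indeed, $k_1$ then increases from $f(0)$ to $+\infty$ and $k_2$ decreases from $f(0)$ to $-\infty$, so one of them vanishes at some $\tau>0$. We thus have

\begin{corollary}
If $f$ is uniformly elliptic and $f(0)\neq0$, then ${\cal W}_f$ contains infinitely many non-congruent immersed tori.
\end{corollary}

\begin{remark}
Two results of \cite{AEG} for $f(0)\neq0$ are now seen to be sharp in every family ${\cal W}_f$ that contains a cylinder. The first one says that a complete surface with $K\geq0$ is a sphere or a cylinder. By Theorem \ref{tori}, there is no $\delta>0$ for which this remains true under the hypothesis $K\geq-\delta$. The second one bounds the height of a compact embedded surface with planar boundary. By cutting the tori $\Sigma_n$ with transverse planes, we see that no such bound exists for immersed surfaces.
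\end{remark}

In view of the examples of Kapouleas \cite{Ka1,Ka2}, one could expect Theorem \ref{main} to hold for every positive genus. This fails already among the linear relations studied by Rosenberg and Sa Earp \cite{RoS}. For $0<b<1$, let
$$
f_b(s)=\frac{\sqrt{1+(1-b^2)^2s}-b}{1-b^2},\qquad s\geq0 .
$$
This function is elliptic, and ${\cal W}_{f_b}$ consists of the surfaces with $H>0$ which satisfy
\begin{equation}\label{linear}
2bH+(1-b^2)K=1 .
\end{equation}
In particular, it contains the cylinder of radius $b$ and the sphere of radius $1+b$.

\begin{theorem}\label{genus}
If $b>0$ is small enough, the genera of the compact surfaces in ${\cal W}_{f_b}$ are exactly $0$ and $1$.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, we only have to exclude the genera greater than one. Let $\psi$ be an immersion in ${\cal W}_{f_b}$ with unit normal $N$, and put $d=1-b$. From the formula for $f_b$ we get $k_2>-b/(1-b^2)$, and so $1+dk_i>0$ for $i=1,2$. Hence the parallel map $\psi-d\,N$ is an immersion, with principal curvatures $\widetilde k_i=k_i/(1+dk_i)<1/d$. Equation \eqref{linear} is equivalent to $\widetilde k_1+\widetilde k_2=1$. So the parallel surface has constant mean curvature $1/2$, and
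\begin{equation}\label{pinch}
-\frac b{1-b}<\widetilde k_2\leq\widetilde k_1<\frac1{1-b}.
\end{equation}

Suppose that there are numbers $b_j\to0$ and compact surfaces $S_j\in{\cal W}_{f_{b_j}}$ of genus at least two. By the Poincar\'e index theorem, the parallel surface of $S_j$ has an umbilical point, which we translate to the origin. These parallel surfaces have uniformly bounded second fundamental form, by \eqref{pinch}. So around each point they are graphs over a disk of fixed radius, and the constant mean curvature equation gives uniform bounds for all the derivatives of these graphs. A subsequence therefore converges smoothly, as pointed immersions, to a complete surface $S$ of mean curvature $1/2$.

The limit has an umbilical point, and it has $K\geq0$ by \eqref{pinch}. Klotz and Osserman \cite{KO} proved that a complete surface of non-zero constant mean curvature on which $K$ does not change sign is a round sphere or a circular cylinder. So $S$ is a round sphere. Since the limit is compact, the surfaces $S_j$ of the subsequence are eventually diffeomorphic to it. This is a contradiction.
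\end{proof}

We do not know whether all genera occur for every uniformly elliptic $f$ with $f(0)\neq0$.

To conclude, we move the tori to the simply connected space form $\mathbb M^3(c)$ of small curvature $c$. For constant mean curvature, a deformation of this kind is due to Umehara and Yamada \cite{UY}.

\begin{corollary}
For every elliptic germ $g$ there exists $c_0>0$ such that, if $|c|<c_0$, then $\mathbb M^3(c)$ contains an immersed torus with $k_1=g(k_2)$.
\end{corollary}

\begin{proof}
Normalize $g(0)=1$, and fix a large $n\in{\cal N}$ together with the rectangle ${\cal R}_n$. The Codazzi equation is the same in $\mathbb M^3(c)$, while the term $cAB$ must be added to the left hand side of \eqref{gauss}. In the proof of Theorem \ref{periodic}, this adds to $G$ a term which tends to zero in $C^1$ as $c\to0$, uniformly on ${\cal R}_n$. So for small $|c|$ the contraction of Step 3 still has a fixed point, which depends continuously on $(\kappa,\mu,c)$.

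We use projective coordinates on $\mathbb M^3(c)$. In them the totally geodesic surfaces are planes, and the metric tends to the Euclidean one as $c\to0$. We prescribe the position and the frame of the immersion at $(0,0)$. As in Lemma \ref{closing} there are four planes of symmetry, with each $\Pi_i$ orthogonal to each $\Lambda_j$, and they depend continuously on $(\kappa,\mu,c)$. For small $|c|$, therefore, $\Pi_0$ and $\Pi_1$ still meet along a geodesic $\ell$. The planes $\Lambda_0$ and $\Lambda_1$ still cut $\ell$, and they must do so orthogonally.

Let $\Theta$ be the angle between the normals of $\Pi_0$ and $\Pi_1$ along $\ell$, and let $D$ be the signed distance from $\ell\cap\Lambda_0$ to $\ell\cap\Lambda_1$. We choose both so that they extend continuously the periods for $c=0$. The strict inequalities for $h_1$ and $h_2$ on the sides of ${\cal R}_n$ persist for small $|c|$. Hence there is a point of ${\cal R}_n$ where $\Lambda_0=\Lambda_1$ and $\Theta=\pi+\pi/n$. The corresponding immersion has periods $(2nU,0)$ and $(0,2V)$.
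\end{proof}

\begin{thebibliography}{BGLZ}\small

\bibitem[Ab]{Ab} U. Abresch, Constant mean curvature tori in terms of elliptic functions, {\it J. Reine Angew. Math.} {\bf 374} (1987), 169--192.

\bibitem[AEG]{AEG} J.A. Aledo, J.M. Espinar, J.A. G\'alvez, The Codazzi equation for surfaces, {\it Adv. Math.} {\bf 224} (2010), 2511--2530; arXiv:0902.2283.

\bibitem[Al]{Al} A.D. Alexandrov, A characteristic property of spheres, {\it Ann. Mat. Pura Appl.} {\bf 58} (1962), 303--315.

\bibitem[BGLZ]{BGLZ} A.E.M. Barbieri, J.A. G\'alvez, Y. Lian, K. Zhang, Asymptotic behavior at infinity of Weingarten surfaces, arXiv:2602.14651.

\bibitem[Bo]{Bo} A.I. Bobenko, All constant mean curvature tori in $\R^3$, $\mathbb S^3$, $\mathbb H^3$ in terms of theta-functions, {\it Math. Ann.} {\bf 290} (1991), 209--245.

\bibitem[Bre]{Bre} S. Brendle, Embedded Weingarten tori in $S^3$, {\it Adv. Math.} {\bf 257} (2014), 462--475.

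\bibitem[Br]{Br} R.L. Bryant, Complex analysis and a class of Weingarten surfaces, arXiv:1105.5589.

\bibitem[Ch]{Ch} S.S. Chern, On special $W$-surfaces, {\it Proc. Amer. Math. Soc.} {\bf 6} (1955), 783--786.

\bibitem[Ei]{Ei} L.P. Eisenhart, {\it A Treatise on the Differential Geometry of Curves and Surfaces}, Ginn, Boston, 1909.

\bibitem[FGM]{FGM} I. Fern\'andez, J.A. G\'alvez, P. Mira, Quasiconformal Gauss maps and the Bernstein problem for Weingarten multigraphs, {\it Amer. J. Math.} {\bf 145} (2023); arXiv:2004.08275.

\bibitem[FM]{FM} I. Fern\'andez, P. Mira, Elliptic Weingarten surfaces: singularities, rotational examples and the halfspace theorem, {\it Nonlinear Anal.} {\bf 232} (2023), 113244.

\bibitem[HW]{HW} P. Hartman, A. Wintner, Umbilical points and $W$-surfaces, {\it Amer. J. Math.} {\bf 76} (1954), 502--508.

\bibitem[Ha]{Ha} H. Hasimoto, Motion of a vortex filament and its relation to elastica, {\it J. Phys. Soc. Japan} {\bf 31} (1971), 293--294.

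\bibitem[Ho]{Ho} H. Hopf, {\it Differential Geometry in the Large}, Lecture Notes in Math. 1000, Springer, Berlin, 1983.

\bibitem[Ka1]{Ka1} N. Kapouleas, Compact constant mean curvature surfaces in Euclidean three-space, {\it J. Differential Geom.} {\bf 33} (1991), 683--715.

\bibitem[Ka2]{Ka2} N. Kapouleas, Constant mean curvature surfaces constructed by fusing Wente tori, {\it Invent. Math.} {\bf 119} (1995), 443--518.

\bibitem[KO]{KO} T. Klotz, R. Osserman, Complete surfaces in $E^3$ with constant mean curvature, {\it Comment. Math. Helv.} {\bf 41} (1966/67), 313--318.

\bibitem[PS]{PS} U. Pinkall, I. Sterling, On the classification of constant mean curvature tori, {\it Ann. of Math.} {\bf 130} (1989), 407--451.

\bibitem[RoS]{RoS} H. Rosenberg, R. Sa Earp, The geometry of properly embedded special surfaces in $\R^3$; e.g., surfaces satisfying $aH+bK=1$, where $a$ and $b$ are positive, {\it Duke Math. J.} {\bf 73} (1994), 291--306.

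\bibitem[ST]{ST} R. Sa Earp, E. Toubiana, Classification des surfaces de type Delaunay, {\it Amer. J. Math.} {\bf 121} (1999), 671--700.

\bibitem[UY]{UY} M. Umehara, K. Yamada, A deformation of tori with constant mean curvature in $\R^3$ to those in other space forms, {\it Trans. Amer. Math. Soc.} {\bf 330} (1992), 845--857.

\bibitem[Wa]{Wa} R. Walter, Explicit examples to the $H$-problem of Heinz Hopf, {\it Geom. Dedicata} {\bf 23} (1987), 187--213.

\bibitem[We]{We} H.C. Wente, Counterexample to a conjecture of H. Hopf, {\it Pacific J. Math.} {\bf 121} (1986), 193--243.

\end{thebibliography}

\end{document}
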